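# A sharp percolation transition with a power-law phase for planar Ginzburg–Landau surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the set of sites at which a two-dimensional gradient field with an even, uniformly convex potential has absolute value at most $h$. We prove that this set has a percolation transition at a finite height $h_{\mathrm c}$. Below $h_{\mathrm c}$ the one-arm probability decays exponentially, and for every $h>h_{\mathrm c}$ it lies between two negative powers of the distance. The main step compares two-sided with one-sided level sets at the cost of a bounded change of level. This comparison also holds for inhomogeneous potentials and for some non-convex ones.

## 1. Introduction and background

A two-dimensional random surface pinned at the boundary of a box of side $N$ typically has height of order $\sqrt{\log N}$. The sites of height between $-h$ and $h$ therefore have vanishing density. We ask whether, for fixed $h$, they can still form long paths, and how the answer changes with $h$.

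Earlier work concerns the Gaussian free field. Crossings of its *one-sided* level sets were studied by Ding–Li [10] and Ding–Wirth–Wu [11]. In the continuum, the two-valued sets of Aru–Sepúlveda–Werner [3] play the role of two-sided level sets. On the lattice there is an extra obstacle: the field can jump from above $h$ to below $-h$ in one step, so a barrier can be assembled from pieces of both signs. Using loop soups, Gao–Nolin–Qian [14] obtained two-sided crossings for $h$ of order $\sqrt{\log\log N}$. Whether a bounded $h$ suffices was left open. The simulations in [15] indicate that it does, with a transition of Berezinskii–Kosterlitz–Thouless type. For free fields with two or more components there is exponential decay at every fixed height [2].

We prove that there is a transition at finite height, from exponential to power-law decay, for all uniformly convex potentials. The arguments use neither Gaussian structure nor a scaling limit. Our main results are Theorems 2.1 and 2.2 below.

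### 1.1. Gradient fields

Fix $0<c_-\le c_+<\infty$. To each edge $e$ of $\mathbb Z^2$ we attach an even function $V_e\in C^2(\mathbb R)$ with
$$c_-\le V_e''\le c_+. \tag{1.1}$$
For finite $D\subset\mathbb Z^2$, let $\mathbb P_D$ be the law of the field $\varphi$ which vanishes outside $D$ and has density proportional to $e^{-H(\varphi)}$ on $\mathbb R^D$, where
$$H(\varphi)=\sum_{e=yz:\ e\cap D\neq\varnothing}V_e(\varphi_y-\varphi_z).$$
We usually drop the subscripts from $V_e$ and $\mathbb P_D$. The model is *homogeneous* if all $V_e$ are equal. Positive constants $c,C$ depend only on $c_\pm$ unless indicated otherwise.

### 1.2. Two-sided level sets

Given $h$, a site $y$ is *low* if $|\varphi_y|\le h$ and *high* otherwise. Paths, connectedness and distance refer to the nearest-neighbour graph. We write "$A\leftrightarrow B$ in $U$" if some path contained in $U$ joins $A$ to $B$. Let $\Lambda_n=[-n,n]^2\cap\mathbb Z^2$ and $\partial\Lambda_n=\Lambda_n\setminus\Lambda_{n-1}$, and define
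$$\theta_n(h)=\sup_{D\supseteq\Lambda_{2n}}\mathbb P_D\big(0\leftrightarrow\partial\Lambda_n\text{ in }\{|\varphi|\le h\}\big).$$

### 1.3. Outline

Section 2 states the results. In Section 3 we deduce Theorem 2.1 from the other statements. Section 4 collects known tools. The comparison results are proved in Section 5, and the sharpness and power-law estimates in Section 6.

## 2. Main results

### 2.1. The percolation transition

**Theorem 2.1 (Transition at finite height).** *For every homogeneous model there is $h_{\mathrm c}\in(0,\infty)$ such that the following hold.*

1. *If $h<h_{\mathrm c}$, there is $\gamma>0$ such that $\theta_n(h)\le e^{-\gamma n}$ for all large $n$.*
2. *If $h>h_{\mathrm c}$, there is $\gamma>0$ such that $n^{-C}\le\theta_n(h)\le n^{-\gamma}$ for all large $n$.*

### 2.2. Two-sided versus one-sided level sets

The finiteness of $h_{\mathrm c}$ comes from the next result, which does not require homogeneity.

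**Theorem 2.2 (Comparison).** *There is $K=K(c_-,c_+)$ with the following property. Let $R\subseteq D$ be a rectangle, and let $A,B\subseteq R$ be connected sets such that every site of $A$ has a neighbour outside $D$. Then for all $h\ge0$,*
$$\mathbb P_D\big(A\leftrightarrow B\text{ in }R\cap\{|\varphi|\le h+K\}\big)\ \ge\ \mathbb P_D\big(A\leftrightarrow B\text{ in }R\cap\{\varphi\le h\}\text{ and in }R\cap\{\varphi\ge-h\}\big).$$

The two paths on the right need not be the same. With $K=0$ the reverse inequality is obvious.

**Corollary 2.3.** *For all $1\le n\le N$ and $h\ge0$,*
$$\mathbb P_{\Lambda_N}\big(\partial\Lambda_N\leftrightarrow\Lambda_n\text{ in }\{|\varphi|\le h+K\}\big)\ge1-4\exp\Big(-\frac{ch^2}{\log(2N/n)}\Big).$$

**Remark 2.4.** Suppose that $e^{-W}$ is a mixture of functions $e^{-V}$ satisfying (1.1). The field with potential $W$ is then a mixture of inhomogeneous models, so Theorem 2.2 and Corollary 2.3 hold for it. This covers the non-convex potentials of Biskup–Kotecký [4].

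### 2.3. Sharpness and power-law decay

**Proposition 2.5 (Sharpness).** *There is $C_0=C_0(c_-,c_+)$ such that, for a homogeneous model, the following holds. If $\theta_n(h)\le n^{-C_0}$ for infinitely many $n$, then $\theta_n(h')$ decays exponentially for every $h'<h$.*

**Proposition 2.6.** *For every $h$ there is $\gamma>0$ such that $\theta_n(h)\le n^{-\gamma}$ for all large $n$.*

**Remark 2.7.** We do not decide whether the decay is exponential at $h_{\mathrm c}$ itself, nor do we show that a one-arm exponent exists. The lower bound on macroscopic crossing probabilities in Corollary 2.3 is obtained for large $h$, rather than for every $h>h_{\mathrm c}$.

## 3. Proof of the transition at finite height

We prove Theorem 2.1 assuming the other results of Section 2. Let $h_{\mathrm c}$ be the supremum of those $h$ for which $\theta_n(h)$ decays exponentially. Part 1 holds by monotonicity in $h$, and part 2 follows from Propositions 2.5 and 2.6. It remains to show that $0<h_{\mathrm c}<\infty$.

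Since $V''\le c_+$, the conditional density of $\varphi_y$ given all other heights is at most $C$. A given set of $n$ sites of $D$ is therefore low with probability at most $(Ch)^n$. Counting paths gives $h_{\mathrm c}>0$.

Next apply Corollary 2.3 with $N=3n$. For large $h$, with probability at least $1/2$ one of the $8n$ sites $x\in\partial\Lambda_n$ is joined to $x+\partial\Lambda_n$ by a low path. Since $\Lambda_{3n}\supseteq x+\Lambda_{2n}$, we get $\theta_n(h)\ge1/(16n)$ for all $n$. Thus $h_{\mathrm c}<\infty$. ∎

## 4. Ingredients from the literature

### 4.1. Stochastic domination

The Holley–Preston theorem [20] says that if probability densities $f,f'$ on $\mathbb R^D$ satisfy
$$f(\varphi\wedge\varphi')f'(\varphi\vee\varphi')\ge f(\varphi)f'(\varphi')\quad\text{for all }\varphi,\varphi', \tag{4.1}$$
then $f'$ stochastically dominates $f$. In particular, fields with convex gradient interactions and arbitrary single-site weights satisfy the FKG inequality and are increasing in their boundary values.

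### 4.2. Concentration and covariances

Let $Q$ be a positive definite quadratic form, and consider a density proportional to $e^{-H}$ with $H-c_-Q/2$ convex. The Brascamp–Lieb inequality [5, 9] says that if $X$ is linear and $X^2\le\sigma^2Q$, then
$$\operatorname{Var}X\le\sigma^2/c_-,\qquad \mathbb P(X-\mathbb EX\ge t)\le e^{-c_-t^2/(2\sigma^2)}\quad(t\ge0). \tag{4.2}$$

We also use the Helffer–Sjöstrand formula [16, 19]. Let $\psi$ have law $\mu\propto e^{-H}$ on $\mathbb R^D$, where $H\in C^2$ has bounded, uniformly positive definite Hessian. Let $G\in C^1$ have bounded gradient $\partial G$. There is a unique $q=(q_y)_{y\in D}$ in the Sobolev space $W^{1,2}(\mu)^D$ such that, for all $f$ in that space,
$$\mathbb E\Big[\sum_y\partial q_y\cdot\partial f_y+f\cdot(\operatorname{Hess}H)\,q\Big]=\mathbb E[f\cdot\partial G]. \tag{4.3}$$
It satisfies $\operatorname{Cov}(\psi_x,G)=\mathbb Eq_x$.

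### 4.3. Shifts

We use the Mermin–Wagner argument in the form of [12]. Let $g$ vanish outside $D$ and put $\|\nabla g\|^2=\sum_{yz}(g_y-g_z)^2$. By (1.1),
$$H(\varphi)+H(\varphi+2g)-2H(\varphi+g)\le c_+\|\nabla g\|^2.$$
The Cauchy–Schwarz inequality then gives, for every event $F$,
$$\mathbb P(\varphi-g\in F)\ge e^{-c_+\|\nabla g\|^2}\,\mathbb P(\varphi\in F)^2. \tag{4.4}$$
Recall that logarithmic interpolation from the value $1$ on $\Lambda_r$ to the value $0$ outside $\Lambda_{r'}$, with $r'\ge2r$, has $\|\nabla g\|^2\le C/\log(r'/r)$.

### 4.4. Coupling of boundary conditions

Write $\operatorname{osc}$ for maximum minus minimum.

**Lemma 4.1.** *There is $\alpha=\alpha(c_-,c_+)>0$ such that the following holds. Let $\xi$ be a boundary condition for $\Lambda_{L^2}$ with oscillation at most $m$, where $m>0$. For every $\varepsilon>0$, the fields with boundary conditions $\xi$ and $0$ can be coupled so that $\operatorname{osc}_{\Lambda_L}(\varphi^\xi-\varphi^0)\le CmL^{-\alpha}$ with probability at least $1-\varepsilon$.*

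*Proof.* After subtracting a constant we have $|\xi|\le m$. As in [13], run the two Langevin dynamics from equilibrium with the same Brownian motions. Their difference solves
$$\dot w_t(y)=\sum_{z\sim y}a_t(yz)\big(w_t(z)-w_t(y)\big),\qquad c_-\le a_t\le c_+,$$
with boundary values $\xi$. By the Poincaré inequality, $\sum_y((\pm w_t(y)-m)^+)^2$ decays exponentially in $t$. Hence almost surely $|w_t|\le2m$ for all large $t$.

The discrete De Giorgi–Nash estimate [8, Section 4] bounds $\operatorname{osc}_{\Lambda_L}w_t$ by $CL^{-\alpha}$ times the supremum of $|w|$ on $[t-L^4,t]\times\Lambda_{L^2}$. It remains to take $t$ large. ∎

## 5. Proofs of the comparison results

Here is the plan. We attach random bonds to the field so that its sign can change only across a closed bond. If paths may use every endpoint of a closed bond, then any barrier has constant sign, and the problem becomes one-sided. We withdraw this permission gradually while raising the level, using a differential inequality of Aizenman–Grimmett type [1].

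The constant in that inequality must not depend on $h$ or $D$. For this we need to know that, near a pivotal site, $|\varphi|$ typically exceeds $h$ by only a bounded amount. We prove this in Sections 5.1 and 5.2. Related bounds along level lines were obtained by Schramm–Sheffield [21] and Miller [18].

### 5.1. A wall close to the boundary

Declare some of the edges meeting $D$ to be *cut*, including all edges which leave $D$, and call the others *intact*. Put
$$H_0(\psi)=\sum_{yz\text{ intact}}V(\psi_y-\psi_z)+\sum_{y\in D}\ \sum_{e\ni y\text{ cut}}V_e(\psi_y).$$
Let $d(y)$ be the distance from $y$ to the set of sites of $D$ incident to a cut edge. A shortest path to that set uses only intact edges.

**Lemma 5.1.** *Let $S\subseteq\{y\in D:d(y)\le2\}$, and let $\psi$ have density proportional to $e^{-H_0}\mathbf 1\{\psi\ge0\text{ on }S\}$. Then $\mathbb E|\psi_x|\le C$ whenever $d(x)\le2$.*

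*Proof.* Let $U\in C^2(\mathbb R)$ be convex, zero on $[0,\infty)$ and positive elsewhere, with $U''$ bounded. For $t\ge0$ consider
$$\mu_t\propto\exp\Big(-H_0(\psi)-\sum_{y\in S}U(\psi_y+t)\Big),$$
and let $m_y(t)$ be the mean of $\psi_y$. By FKG and symmetry, $m_y(t)\ge0$, and $m_y(t)\to0$ as $t\to\infty$. By (4.2), differences along intact edges have bounded variance, as do the heights $\psi_y$ with $d(y)\le2$. Also
$$\rho(t):=\max_{y\in S}\mu_t(\psi_y<1-t)\le e^{-c_1t^2}\qquad(t\ge2), \tag{5.1}$$
with $c_1=c_1(c_-)>0$. It suffices to prove $m_x(0)\le C$ uniformly in $U$, since we can then replace $U$ by $jU$ and let $j\to\infty$.

Suppose first that $d(x)=0$. Put
$$b_y=\mathbf 1_S(y)U''(\psi_y+t),\qquad k_y=\sum_{e\ni y\text{ cut}}V_e''(\psi_y),$$
and, with expectations taken under $\mu_t$,
$$\mathcal E(f,f')=\mathbb E\Big[\sum_y\partial f_y\cdot\partial f'_y+\sum_{yz\text{ intact}}V''(\psi_y-\psi_z)(f_y-f_z)(f'_y-f'_z)\Big].$$
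Apply (4.3) with $G=\sum_{y\in S}U'(\psi_y+t)$. Then $-m_x'(t)=\mathbb Eq_x$, where $q$ and $v:=1-q$ satisfy
$$\mathcal E(q,f)+\mathbb E\sum_y(k_y+b_y)q_yf_y=\mathbb E\sum_yb_yf_y,$$
$$\mathcal E(v,f)+\mathbb E\sum_y(k_y+b_y)v_yf_y=\mathbb E\sum_yk_yf_y.$$
Testing with the negative parts of $q$ and $v$ shows that $0\le q\le1$.

Let $\eta_y(\psi)$ be bounded Lipschitz functions with $\eta_yb_y=0$. Test the second equation with $f=\eta^2/(1+v)$. This gives
$$\tfrac12\,\mathbb E\sum_yk_yq_y\eta_y^2\le\mathcal E\Big(1+v,\frac{\eta^2}{1+v}\Big)\le\mathcal E(\eta,\eta). \tag{5.2}$$
The last step uses Picone's inequalities, valid for $w>0$:
$$\partial w\cdot\partial(\eta^2/w)\le|\partial\eta|^2,\qquad (w_y-w_z)\Big(\frac{\eta_y^2}{w_y}-\frac{\eta_z^2}{w_z}\Big)\le(\eta_y-\eta_z)^2.$$

For $r\ge2$, let $\zeta\in[0,1]$ be a logarithmic cutoff with $\zeta_x=1$, support in $x+\Lambda_r$, and $\|\nabla\zeta\|^2\le C/\log r$. Take $\eta_y=\zeta_y\min\{(\psi_y+t)^+,1\}$ on $S$ and $\eta_y=\zeta_y$ elsewhere. Each $\eta_y$ differs from $\zeta_y$ with probability at most $\rho(t)$. Since $k_x\ge c_-$, (5.2) yields
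$$\mathbb Eq_x\le C/\log r+Cr^2\rho(t).$$
By (5.1), the choice $r=2e^{c_1t^2/4}$ gives $\mathbb Eq_x\le C/t^2$ for $t\ge2$. Integrating over $t$, and using $q\le1$ for $t\le2$, we obtain $m_x(0)\le C$.

Finally let $t=0$. Integration by parts in $\psi_y$, together with $U'\le0$, gives
$$\sum_{z:\ yz\text{ intact}}\mathbb EV'(\psi_z-\psi_y)\le\sum_{e\ni y\text{ cut}}\mathbb EV_e'(\psi_y).$$
By the variance bounds, replacing each argument by its mean causes an error of at most $C$. All means are nonnegative, so $m_z\le C(1+m_y)$ for every intact edge $yz$. Two applications extend the bound to $d(x)\le2$. ∎

### 5.2. Bonds and local heights

We use the Edwards–Sokal representation of the signs of a random surface; see [7, 17]. Write $a_y=|\varphi_y|$. Given $\varphi$, declare the edges $yz$ *closed* independently with probabilities
$$\exp\{V(\varphi_y-\varphi_z)-V(a_y+a_z)\},$$
and *open* otherwise. The endpoints of an open bond have the same sign. For $u,v\ge0$ set
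$$\Delta(u,v)=V(u+v)-V(u-v),\qquad w_0=e^{-V(u+v)},\qquad w_1=w_0(e^\Delta-1).$$
Summing over signs, the pair formed by $a$ and the bond configuration $\omega$ has density proportional to
$$2^{k(\omega)}\prod_{yz}w_{\omega(yz)}(a_y,a_z), \tag{5.3}$$
where $k(\omega)$ is the number of open clusters in $D$.

The function $\Delta$ vanishes on both axes, and $2c_-\le\partial_u\partial_v\Delta\le2c_+$. Hence $\Delta\ge2c_-uv$ and $0\le\partial_u\Delta\le2c_+v$. With $\kappa=c_+/c_-$, it follows that for $i=0,1$ and $u,v>0$,
$$-V'(u+v)\le\partial_u\log w_i(u,v)\le-V'(u-v)+\kappa/u. \tag{5.4}$$

**Lemma 5.2 (Local heights).** *Let $h\ge1$ and $T\subseteq D$. Let $\Gamma$ be an event of positive probability which specifies whether each site of $T$ is high or low, and specifies the states of some bonds inside $D$ that meet $T$. Call a site of $D$* tied *if it is specified to be low, is an endpoint of a bond specified to be closed, or has a neighbour outside $D$.*

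*Suppose that every site of $T$ is within distance $1$ of a tied site. Then*
$$\mathbb E\big[(|\varphi_y|-h)^+\mid\Gamma\big]\le C$$
*for every $y$ within distance $2$ of a tied site.*

*Proof.* Let $S$ consist of the sites of $D$ within distance $1$ of $T$, and condition also on the signs in $S$. The conditional density $f$ of $\varphi$ is then supported on a product of intervals. These equal $\mathbb R$ outside $S$, and have left endpoint at most $h$ on $S$.

Cut the edges which leave $D$, are specified to be closed, or meet a site specified to be low. Then $d\le2$ on $S$. Let $\psi$ be as in Lemma 5.1. Define $\delta_3=0$ and $c_-\delta_j=3c_+\delta_{j+1}+4\kappa$ for $j=2,1,0$, and put
$$g_y=\delta_0+\dots+\delta_{\min\{d(y),2\}}.$$
Let $f'$ be the density of $\varphi'=h+g+\psi$. We claim that $f'$ dominates $f$. This bounds the mean of $(\varphi_y-h)^+$, and the same argument applies to $-\varphi$.

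The two supports are ordered as (4.1) requires. It therefore suffices to show, on these supports, that
$$\partial_y\log f(\varphi)\le\partial_y\log f'(\varphi')\qquad\text{whenever }\varphi\le\varphi'\text{ and }\varphi_y=\varphi'_y. \tag{5.5}$$
Indeed, for arbitrary $\varphi,\varphi'$ we get (4.1) by integrating (5.5) along the parallel segments from $\varphi\wedge\varphi'$ to $\varphi$ and from $\varphi'$ to $\varphi\vee\varphi'$.

In the situation of (5.5), if $y\in S$ then $\varphi_y>h\ge1$. By (5.4), an intact edge $yz$ contributes to the left side at most
$$-V'(\varphi'_y-\varphi'_z)+\kappa\mathbf 1_S(y)=-V'(\psi_y-\psi_z+g_y-g_z)+\kappa\mathbf 1_S(y).$$
A cut edge at $y$ is either specified to be closed or has height at most $h$ at its other end. It contributes at most
$$-V'(\varphi_y-h)+\kappa\mathbf 1_S(y)=-V'(\psi_y+g_y)+\kappa\mathbf 1_S(y).$$
The corresponding contributions to the right side are $-V'(\psi_y-\psi_z)$ and $-V'(\psi_y)$.

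If $d(y)=j\le2$, the terms involving $g$ lower the contribution of one edge by at least $c_-\delta_j$, and raise each of the other three by at most $c_+\delta_{j+1}$. The net decrease is at least $4\kappa$. If $d(y)\ge3$, then $y\notin S$ and $g$ is maximal at $y$. In both cases (5.5) holds. ∎

### 5.3. Proof of Theorem 2.2

By increasing $K$ we may assume $h\ge2$. Call a site of $R$ *exposed* if it is an endpoint of a closed bond contained in $R$. Mark the sites independently with probability $s$. A site is *passable* if it is low, or if it is both exposed and marked. Let $E$ be the event that a passable path in $R$ joins $A$ to $B$, and let $\Phi(h,s)=\mathbb P(E)$. We show that
$$\partial_s\Phi\le K\,\partial_h\Phi\qquad(h\ge2,\ 0<s<1). \tag{5.6}$$

Let $\mathcal P_x$ be the event that $x$ is high and exposed, and that $E$ holds if $x$ is declared passable but fails if $x$ is declared impassable. Let $\mathcal Q_y$ be the event that $E$ holds if $y$ is declared low but fails if $y$ is declared high. Write $\varrho_y$ for the conditional density of $a_y$ given $\omega$ and the other absolute values. The function $\Phi$ is $C^1$, and
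$$\partial_s\Phi=\sum_{x\in R}\mathbb P(\mathcal P_x),\qquad\partial_h\Phi=\sum_{y\in R}p_y,\qquad p_y:=\mathbb E[\mathbf 1_{\mathcal Q_y}\varrho_y(h)].$$
Fix $x$, and let $\mathcal N$ consist of $x$ and its neighbours in $R$. For (5.6) it is enough to prove
$$\mathbb P(\mathcal P_x)\le C\sum_{y\in\mathcal N}p_y. \tag{5.7}$$

*Step 1: bounding the nearby heights.* Let $W$ be the set of sites joined to $A$ by passable paths in $R$ when $x$ is declared passable. Let $T$ consist of $A$, $W$ and the neighbours of $W$ in $R$. The value of $W$, and whether $\mathcal P_x$ occurs, are determined by the marks and the high/low pattern on $T$, together with the bonds of $R$ meeting $T$.

On $\mathcal P_x$ we have $x\in W$, and all sites of $A\cup W$ are tied. Thus, given the marks, $\mathcal P_x$ is a disjoint union of events to which Lemma 5.2 applies. Hence there is $M=M(c_-,c_+)$ such that the event
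$$\mathcal G=\{a_y\le h+M\text{ for all }y\text{ within distance }2\text{ of }x\}$$
satisfies $\mathbb P(\mathcal P_x)\le2\,\mathbb P(\mathcal P_x\cap\mathcal G)$.

*Step 2: single-site estimates.* Suppose that $a\le h+M$ at the neighbours of $y$. By (5.3) and (5.4), $(\log\varrho_y)'\le C$ on $[h-1,\infty)$ and $(\log\varrho_y)'\ge-Ch$ on $(0,1]$. Therefore
$$\int_h^{h+M}\varrho_y\le C\varrho_y(h),\qquad \varrho_y(h)\le C\int_{h-1}^h\varrho_y,\qquad\int_0^{1/h}\varrho_y\le C\int_{1/h}^{2/h}\varrho_y. \tag{5.8}$$
Moving $a_y$ within $(0,2/h]$ affects neither $\mathcal P_x$ nor $\mathcal G$. Applying the third inequality at each neighbour of $x$ in $R$, we get
$$\mathbb P(\mathcal P_x)\le C\,\mathbb P\big(\mathcal P_x\cap\mathcal G\cap\{a>1/h\text{ on }\mathcal N\}\big).$$

*Step 3: opening bonds.* On the last event, open all bonds of $R$ at $x$. Since $a_x>h$, each newly opened bond $xy$ multiplies the density (5.3) by at least
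$$(e^{\Delta(a_x,a_y)}-1)/2\ge c_-a_xa_y\ge c_-.$$
The operation is at most $16$-to-one. It makes $x$ impassable, creates no passable sites, and changes passability only within $\mathcal N$.

Let $\mathcal R$ be the event that $\mathcal G$ holds, $E$ fails, and $E$ would hold if all of $\mathcal N$ were declared low. The new configuration belongs to $\mathcal R$, so $\mathbb P(\mathcal P_x)\le C\,\mathbb P(\mathcal R)$.

*Step 4: lowering sites.* Let $\mathcal R_j$ be the part of $\mathcal R$ on which exactly $j$ sites of $\mathcal N$ are high. Then $\mathcal R_0=\varnothing$. On $\mathcal R_j$, take a high site $y\in\mathcal N$. Either $\mathcal Q_y$ holds, or moving $a_y$ into $[h-1,h]$ produces a configuration in $\mathcal R_{j-1}$. By the first two inequalities in (5.8),
$$\mathbb P(\mathcal R_j)\le C\sum_{y\in\mathcal N}p_y+C\,\mathbb P(\mathcal R_{j-1}).$$
Since $j\le5$, this proves (5.7), and hence (5.6).

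*Step 5: conclusion.* By (5.6), $\Phi(h+K,0)\ge\Phi(h,1)$, and $\Phi(h+K,0)$ is the left side of the inequality in the theorem. It remains to show that, for $s=1$, the event on the right side implies $E$. We use a parity argument as in [22].

Let $\Pi_+$ and $\Pi_-$ be the sets of impassable sites with positive and negative height. An impassable site has the same sign as all its neighbours in $R$. So no edge or unit square of $R$ meets both $\Pi_+$ and $\Pi_-$.

Add a vertex $\mathsf a$ joined to all of $A$ and a vertex $\mathsf b$ joined to all of $B$. Since $A$ and $B$ are connected, the cycle space modulo $2$ is generated by the unit squares and by the triangles which $\mathsf a$ and $\mathsf b$ form with edges of $A$ and $B$, respectively.

Suppose that $E$ fails. Let $W$ consist of $\mathsf a$ and the sites joined to $A$ by passable paths. Every edge leaving $W$ ends in $\Pi_+\cup\Pi_-$. Let $F$ be the set of those ending in $\Pi_+$. Each generating cycle contains an even number of edges of $F$, and hence so does every cycle.

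Now extend the two one-sided paths to run from $\mathsf a$ to $\mathsf b$. The path in $\{\varphi\le h\}$ contains no edge of $F$. The path in $\{\varphi\ge-h\}$ avoids $\Pi_-$, so it contains an odd number of them. This is a contradiction. ∎

### 5.4. Proof of Corollary 2.3

Apply Theorem 2.2 with $R=D=\Lambda_N$, $A=\partial\Lambda_N$ and $B=\Lambda_n$. By symmetry it suffices to bound the probability of the event $F$ that no path in $\{\varphi\le h\}$ joins $A$ to $B$. We follow the exploration argument of [6].

Reveal $\varphi$ on $A$, on the clusters of $\Lambda_N\cap\{\varphi\le h\}$ meeting $A$, and on the neighbours of these clusters. On $F$, the unrevealed set contains $\Lambda_{n-1}$, and all its boundary values exceed $h$. Let $X$ be the average of $\varphi$ over $\Lambda_{n-1}$. By monotonicity in the boundary values and symmetry, $\mathbb P(X\ge h\mid F)\ge1/2$.

The standard bound on the Green function of $\Lambda_N$ gives $X^2\le C\log(2N/n)\|\nabla\varphi\|^2$. By (4.2),
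$$\mathbb P(F)\le2\,\mathbb P(X\ge h)\le2\exp\big(-ch^2/\log(2N/n)\big).\qquad∎$$

## 6. Proofs of sharpness and power-law decay

### 6.1. Proof of Proposition 2.5

Fix $h'<h_1<h$. Let $F_L(u)$ be the event that $\varphi$ has oscillation at most $2u$ along some path in $\Lambda_L$ from $0$ to $\partial\Lambda_L$. Put $\ell=L^2$ and $\pi_L=\mathbb P_{\Lambda_\ell}(F_L(h_1))$.

Suppose that $L$ is large and $\pi_L>L^{-5}$. By (4.2), $|\varphi_0|\le C\log L$ except with probability $L^{-5}/2$. By a union bound, there is $b\in(h-h_1)\mathbb Z$ with $|b|\le C\log L$ such that
$$\mathbb P_{\Lambda_\ell}\big(0\leftrightarrow\partial\Lambda_L\text{ in }\{|\varphi-b|\le h\}\big)\ge L^{-6}.$$
Apply (4.4) with a function which equals $-b$ on $\Lambda_L$, vanishes outside $\Lambda_\ell$, and has $\|\nabla g\|^2\le C\log L$. We get $\theta_L(h)>L^{-C_0}$ for a constant $C_0=C_0(c_-,c_+)$. Under the hypothesis of the proposition, therefore, $\pi_L\le L^{-5}$ for arbitrarily large $L$. We fix a sufficiently large such $L$.

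Call $x$ *rough* if $\varphi$ has oscillation greater than $L^{\alpha/2}$ on $x+\partial\Lambda_{\ell+1}$. Call $x$ *active* if it is not rough and the translate of $F_L(h')$ by $x$ occurs. Consider $m$ sites whose boxes $x+\Lambda_{\ell+1}$ are disjoint and contained in $D$. By the Markov property and Lemma 4.1, they are all active with probability at most $\pi_L^m\le L^{-5m}$.

If they are all rough, the boundary of each box contains sites $y_j,z_j$ with $\varphi_{y_j}-\varphi_{z_j}>L^{\alpha/2}$. Effective resistances within one box are at most $C\log L$, so
$$\Big(\sum_j(\varphi_{y_j}-\varphi_{z_j})\Big)^2\le Cm\log L\,\|\nabla\varphi\|^2.$$
By (4.2), all $m$ sites are rough with probability at most $(C\ell^2e^{-cL^\alpha/\log L})^m\le L^{-5m}$.

Now suppose that a path in $\{|\varphi|\le h'\}$ joins $0$ to $\partial\Lambda_n$, and let $k=\lfloor n/(3\ell)\rfloor$. Starting from $x_1=0$, choose sites $x_1,\dots,x_k$ on the path, each at sup-norm distance exactly $3\ell$ from the set of its predecessors. Their boxes are disjoint and contained in $\Lambda_n$, and each site is rough or active.

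These sites form a connected set in a graph of degree $24\ell$, so there are at most $(C\ell)^k$ possible sets. Either at least half of the sites are rough or at least half are active. Hence
$$\theta_n(h')\le2\,(C\ell)^k\,2^kL^{-5k/2}\le2\,(C L^{-1/2})^k,$$
which decays exponentially in $n$ since $L$ is large. ∎

### 6.2. Proof of Proposition 2.6

We may assume $h\ge2$. Fix $D\supseteq\Lambda_{2n}$. We first pass to a bond model whose clusters have a convenient boundary. We then show that a long arm in that model forces the field to be bounded on average at many scales.

*Step 1: thinning.* Delete sites independently with probability $s\le1/2$. Let $\Psi(u,s)$ be the probability that undeleted sites of $\Lambda_n\cap\{|\varphi|\le u\}$ join $0$ to $\partial\Lambda_n$. Let $\mathcal Q_y$ be the event that $y$ is pivotal for this connection, and let $\varrho_y$ now denote the conditional density of $\varphi_y$ given the other heights. Then
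$$-\partial_s\Psi=\sum_y\mathbb P(\mathcal Q_y,\ |\varphi_y|\le u),\qquad\partial_u\Psi\ge\tfrac12\sum_y\mathbb E[\mathbf 1_{\mathcal Q_y}\varrho_y(u)].$$

Decompose $\mathcal Q_y\cap\{|\varphi_y|\le u\}$ according to the cluster of $0$ with $y$ undeleted, as in Step 1 of Section 5.3. By Lemma 5.2, with conditional probability at least $1/2$ we have $|\varphi|\le u+C$ at all neighbours of $y$. In that case $\varrho_y(u)\ge c(h)$, uniformly for $u\in[h,h+1]$. Thus $-\partial_s\Psi\le C(h)\,\partial_u\Psi$ in this range, and there is $s=s(h)>0$ with
$$\Psi(h,0)\le\Psi(h+1,s). \tag{6.1}$$

*Step 2: safe bonds.* Let $\lambda>h+1$. Given $\varphi$, declare the edges $yz$ inside $D$ *unsafe* independently with probabilities
$$\exp\Big\{V(\varphi_y-\varphi_z)-V\big(\max\{|\varphi_y-\varphi_z|,\ 2\lambda-|\varphi_y+\varphi_z|\}\big)\Big\}.$$
Both endpoints of a safe bond have $|\varphi|\le\lambda$. Let $W$ be the safe cluster of $0$, and let $\mathcal A$ be the event that $W$ meets $\partial\Lambda_n$.

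Choose $\lambda=\lambda(h)$ so large that an edge with $|\varphi|\le h+1$ at both ends is unsafe with probability at most $s/2$. For each such unsafe edge, delete its left or lower endpoint. Given $\varphi$, sites are then deleted independently with probability at most $s$. By (6.1), $\Psi(h,0)\le\mathbb P(\mathcal A)$.

On $\mathcal A$, condition on $W$ and on the heights in $W$. An edge from a site of $W$ with height $v$ to a site of $D\setminus W$ with height $t$ has weight $\max\{w_+(t),w_-(t)\}$, where
$$w_\pm(t)=\exp\{-V(\lambda\mp v+|t\mp\lambda|)\}.$$
Differentiating on each of the three intervals determined by $\pm\lambda$, and using $|v|\le\lambda$, shows that $w_-/w_+$ is nonincreasing.

By FKG, the conditional field is therefore dominated by the field in which these weights are replaced by $w_+$ and the heights on $W$ and outside $D$ are replaced by $\lambda$. That field is symmetric about $\lambda$. It satisfies (4.2) with $Q$ the Dirichlet form of $D\setminus W$.

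*Step 3: averages over annuli.* Let $r\ge 8$ be an integer, and let $m$ be maximal with $r^{m+1}\le n$. For $1\le j\le m$, let $X_j$ be the average of $\varphi$ over $\Lambda_{2r^j}\setminus\Lambda_{r^j}$. On $\mathcal A$, each cycle $\partial\Lambda_i$ with $1\le i\le n$ meets $W$. The Cauchy–Schwarz inequality along these cycles gives $X_j(\psi)^2\le C\|\nabla\psi\|^2$ for every $\psi$ vanishing on $W$.

Apply Step 2 to $\varphi$ and to $-\varphi$. There is then $b=b(h)$ with $\mathbb P(|X_j|>b\mid\mathcal A)\le1/4$ for all $j$. By Markov's inequality,
$$\mathbb P(\mathcal A)\le2\sum_{J\subseteq\{1,\dots,m\}:\ |J|\ge m/2}\mathbb P(F_J),\qquad F_J=\{|X_j|\le b\text{ for all }j\in J\}. \tag{6.2}$$

*Step 4: shifting.* Fix $J$ and a positive integer $\tau$. For $t\in\{0,\dots,\tau-1\}^J$, logarithmic interpolation gives a function $g^t$ which vanishes outside $\Lambda_n$, equals $3bt_j$ on the $j$th annulus for each $j\in J$, and satisfies
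$$\|\nabla g^t\|^2\le Cmb^2\tau^2/\log r.$$
Choose $r=r(h,\tau)$ so that the right side is at most $m/c_+$. The events $\{\varphi-g^t\in F_J\}$ are disjoint, so (4.4) gives
$$\tau^{m/2}e^{-m}\,\mathbb P(F_J)^2\le1.$$
With $\tau$ a sufficiently large absolute constant, (6.2) yields $\mathbb P(\mathcal A)\le2e^{-m}$. Since $m\ge\log n/\log r-2$ and all bounds are uniform in $D$, the proposition follows. ∎

## References

[1] M. Aizenman and G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. *J. Stat. Phys.* 63, 1991.

[2] J. Aru, C. Garban and A. Sepúlveda. Percolation for 2D classical Heisenberg model and exit sets of vector valued GFF. *Comm. Math. Phys.* 406, 2025.

[3] J. Aru, A. Sepúlveda and W. Werner. On bounded-type thin local sets of the two-dimensional Gaussian free field. *J. Inst. Math. Jussieu* 18, 2019.

[4] M. Biskup and R. Kotecký. Phase coexistence of gradient Gibbs states. *Probab. Theory Related Fields* 139, 2007.

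[5] H. J. Brascamp and E. H. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. *J. Funct. Anal.* 22, 1976.

[6] J. Bricmont, J. L. Lebowitz and C. Maes. Percolation in strongly correlated systems: the massless Gaussian field. *J. Stat. Phys.* 48, 1987.

[7] O. Cohen-Alloro and R. Peled. Rarity of extremal edges in random surfaces and other theoretical applications of cluster algorithms. *Ann. Appl. Probab.* 30, 2020.

[8] T. Delmotte and J.-D. Deuschel. On estimating the derivatives of symmetric diffusions in stationary random environment, with applications to ∇φ interface model. *Probab. Theory Related Fields* 133, 2005.

[9] J.-D. Deuschel, G. Giacomin and D. Ioffe. Large deviations and concentration properties for ∇φ interface models. *Probab. Theory Related Fields* 117, 2000.

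[10] J. Ding and L. Li. Chemical distances for percolation of planar Gaussian free fields and critical random walk loop soups. *Comm. Math. Phys.* 360, 2018.

[11] J. Ding, M. Wirth and H. Wu. Crossing estimates from metric graph and discrete GFF. *Ann. Inst. H. Poincaré Probab. Statist.* 58, 2022.

[12] J. Fröhlich and C. Pfister. On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems. *Comm. Math. Phys.* 81, 1981.

[13] T. Funaki and H. Spohn. Motion by mean curvature from the Ginzburg–Landau ∇φ interface model. *Comm. Math. Phys.* 185, 1997.

[14] Y. Gao, P. Nolin and W. Qian. Percolation of discrete GFF in dimension two II. Connectivity properties of two-sided level sets. Preprint, 2024.

[15] Geometric Berezinskii–Kosterlitz–Thouless transition in two-sided level set percolation of the discrete Gaussian free field. arXiv:2612.30316, 2026.

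[16] B. Helffer and J. Sjöstrand. On the correlation for Kac-like models in the convex case. *J. Stat. Phys.* 74, 1994.

[17] P. Lammers and S. Ott. Delocalisation and absolute-value-FKG in the solid-on-solid model. *Probab. Theory Related Fields* 188, 2024.

[18] J. Miller. Universality for SLE(4). arXiv:1010.1356, 2010.

[19] A. Naddaf and T. Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. *Comm. Math. Phys.* 183, 1997.

[20] C. J. Preston. A generalization of the FKG inequalities. *Comm. Math. Phys.* 36, 1974.

[21] O. Schramm and S. Sheffield. Contour lines of the two-dimensional discrete Gaussian free field. *Acta Math.* 202, 2009.

[22] Á. Timár. Boundary-connectivity via graph theory. *Proc. Amer. Math. Soc.* 141, 2013.
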